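\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lf}{\operatorname{left}}
\newcommand{\rf}{\operatorname{right}}

\title{Nested Dissection Meets Variable Fixing:\\
Planar Min-Cost Flow in Strongly Polynomial Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a strongly polynomial algorithm that finds a minimum-cost flow in an $n$-vertex planar graph with arbitrary real costs, capacities and demands in $\Ot(n^{17/9})$ expected time. The best earlier bound known to us is $O(n^2\log n)$. It comes from running Orlin's algorithm [STOC'88] with linear-time planar shortest paths [Henzinger-Klein-Rao-Subramanian, STOC'94].

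Quadratic time is a natural barrier, because the data can span $\Omega(n)$ scales and known methods search the whole graph at each scale. To get past it, we adapt the design that Dong et al.\ [SODA'22] used for small integer data: an outer method whose iterations are sparse on average, and a separator-based data structure that executes a sparse iteration without writing down the flow. The result is a reduction from real demands to small integer demands. Planar duality exchanges costs with demands, so a second application of the same reduction handles real costs.

If either the costs, or the capacities and demands, are polynomially bounded integers, the running time is $\Ot(n^{5/3})$.
\end{abstract}

\tableofcontents

\section{Introduction}

An algorithm is \emph{strongly polynomial} if its number of arithmetic operations is polynomial in the number of input values, whatever those values are, and it runs in polynomial space on rational inputs. Tardos~\cite{Tar85} gave the first such algorithm for minimum-cost flow. Orlin~\cite{Orl93} then reduced the problem to $O(m\log n)$ shortest path computations, which take $O(n^2\log n)$ time in total on a planar graph~\cite{HKRS97}.

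Since then, two restrictions of the planar problem have been solved in nearly-linear time. Without costs, flows with real capacities can be found in $\Ot(n)$ time\footnote{The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$. It never hides a dependence on the numerical data.}~\cite{MN95,FR06,BK09,BKMNW17}. With costs, but with all data integral and bounded by $M$, Dong, Gao, Goranci, Lee, Peng, Sachdeva and Ye~\cite{DGG22} achieve $\Ot(n\log M)$ time. For unrestricted data it has remained open, to our knowledge, whether any subquadratic bound is possible. We show that one is.

\begin{theorem}[Main result]\label{thm:main}
Let $G$ be a directed planar graph with $n$ vertices and $O(n)$ arcs, with real demands, real costs, and capacities in $[0,\infty]$. There is a strongly polynomial algorithm that computes a minimum-cost flow, or reports that the problem is infeasible or unbounded, in $\Ot(n^{17/9})$ expected time. There is also a deterministic one that runs in $n^{17/9+o(1)}$ time.
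\end{theorem}

Real numbers are only added, subtracted and compared, each at unit cost. On the way to Theorem~\ref{thm:main} we obtain a better bound for inputs in which only one side of the data is unrestricted.

\begin{theorem}[One-sided real data]\label{thm:onesided}
In the setting of Theorem~\ref{thm:main}, suppose that either
\begin{enumerate}
\item the costs are integers of absolute value $n^{O(1)}$, or
\item the demands and the finite capacities are integers of absolute value $n^{O(1)}$.
\end{enumerate}
Then the expected running time is $\Ot(n^{5/3})$.
\end{theorem}

Both theorems come from one reduction (Theorem~\ref{thm:reduction}). It turns a $T$-time algorithm for small integer demands into an $\Ot(n^{4/3}T^{1/3})$-time algorithm for real demands. Starting from the algorithm of~\cite{DGG22}, two applications give the exponents $1\to 5/3\to 17/9$. We do not claim that these exponents are optimal.

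\subsection{Previous work}

Table~\ref{tab:prior} lists the bounds closest to ours.

\begin{table}[H]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Graphs & Data & Time bound & Reference\\
\hline\hline
General & integers & $m^{1+o(1)}\log^2 M$ & \cite{CKL22,BCK23}\\
\hline
Planar & integers & $\Ot(n\log M)$ & \cite{DGG22}\\
\hline
General & reals & $O(m\log n\,(m+n\log n))$ & \cite{Orl93}\\
\hline
Planar & reals & $O(n^2\log n)$ & \cite{Orl93,HKRS97}\\
\hline
\textbf{Planar} & \textbf{reals} & $\Ot(n^{17/9})$ & \textbf{this paper}\\
\hline
Outerplanar & reals & $O(n\log^2 n)$ & \cite{KN13}\\
\hline
\end{tabular}
\caption{Exact algorithms for min-cost flow with $n$ vertices and $m$ arcs. For integer data, $M$ is the largest absolute value in the input.}
\label{tab:prior}
\end{table}

\paragraph{Strongly polynomial flow algorithms.}
Variable fixing was introduced by Tardos~\cite{Tar85}. One solves a rounded instance and uses a proximity bound to learn a constraint that is tight at the true optimum. The version that rounds demands and contracts arcs with large flow was developed by Fujishige~\cite{Fuj86}, Galil and Tardos~\cite{GT88}, and Orlin~\cite{Orl93}. Orlin observed that a vertex is contracted soon after its demand becomes significant. Our outer method is a form of this scheme, and we claim no novelty for it.

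Orlin's $O(nm)$ maximum flow algorithm~\cite{Orl13} runs a weakly polynomial solver on a compressed graph in each phase, and charges the size of that graph to later contractions. Dadush, Orlin, Sidford and V\'egh~\cite{DOSV26} extended that approach. Their compressed graphs preserve reachability. With costs one has to preserve exact distances.

\paragraph{Min-cost flow on planar graphs.}
The first subquadratic weakly polynomial bound is due to Imai and Iwano~\cite{II90}. It was improved to $\Ot(n^{3/2}\log M)$ by Daitch and Spielman~\cite{DS08}, and then to $\Ot(n\log M)$ in~\cite{DGG22}. All three are interior point methods (IPMs). For unit capacities there are subquadratic combinatorial algorithms~\cite{AKLR18,LR19,KS19}. Like ours, they search for augmenting paths in a compressed graph, but they scale integer costs.

\paragraph{Distances and duality in planar graphs.}
We use the dense distance graphs of Fakcharoenphol and Rao~\cite{FR06} and their later refinements~\cite{Kle05,KMS13,KMNS17,GK18}. Writing a planar circulation in terms of face potentials goes back to Hassin~\cite{Has81} and to Miller and Naor~\cite{MN95}. Kaplan and Nussbaum~\cite{KN13} used this representation to turn a min-cost flow problem into one on the dual graph, and so obtained their outerplanar algorithm. Lemma~\ref{lem:dual} is the uncapacitated form of that transformation.

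\subsection{Challenges}

\paragraph{Challenges from the number of scales.}
In nearly-linear time, a weakly polynomial solver reads only polylogarithmically many leading bits of the data. This may be enough to fix just one arc, so there can be $\Omega(n)$ phases. The preprocessing of Frank and Tardos~\cite{FT87} does not help, since it produces integers with polynomially many bits. A typical phase must therefore run in sublinear time. It cannot even write down its flow or its potentials.

\paragraph{Challenges from having two kinds of real data.}
At the other extreme, a phase can involve $\Omega(n)$ significant demands. Routing them along one shortest path at a time is then too slow. An IPM does not apply either, because the phase has rounded only the demands and the costs are still real. Rounding the costs too would invalidate the fixing rule, which needs an exact optimum for the true costs.

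\subsection{Our approaches}

The idea we take from~\cite{DGG22} is to pair an outer method whose iterations touch few coordinates in total with a separator-based structure on which $K$ coordinates can be handled at size about $\sqrt{nK}$. There, the outer method is a robust IPM and a region is represented by a Schur complement on its boundary. Here, the outer method is variable fixing and a region is represented by its boundary distances, which are the $(\min,+)$ analogue of a Schur complement. One level of dissection is enough for our purposes.

\paragraph{Technique 1: Two kinds of phases.}
If $K_i$ demands survive the rounding in phase $i$, then $\sum_i K_i=O(n)$. For a parameter $r$, only $O(r)$ phases can have $K_i>n/r$. We solve each of those on the whole graph with a black-box solver. Every other phase performs $\Ot(K_i)$ shortest path searches, each in $\Ot(n/\sqrt r)$ time.

\paragraph{Technique 2: Implicit flows.}
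An augmenting path may cross every piece of the dissection, and recording it would invalidate every stored distance. We store the flow only as a forest of shipments between terminals. A stretch of a path is expanded into arcs only when doing so yields a contraction. Hence the whole algorithm makes fewer than $n$ expansions.

\paragraph{Technique 3: Applying the reduction on both sides.}
The black box must handle small integer demands and real costs. In the planar dual, such an instance has real demands and small integer costs. We solve it by a second copy of the same algorithm. That copy's black box sees only small integers, so it can be the IPM of~\cite{DGG22}.

\section{Overview}\label{sec:overview}

This section states the components and derives Theorems~\ref{thm:main} and~\ref{thm:onesided} from them. The components are proved in Sections~\ref{sec:fixing} to~\ref{sec:dual} and in Appendix~\ref{sec:appendix}.

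\subsection{Flows and potentials}

We work with uncapacitated problems. An \emph{instance} $(G,c,d)$ consists of a planar digraph $G=(V,E)$, lengths $c\in\R^E$, and demands $d\in\R^V$ that sum to zero. Its \emph{size} is $|V|+|E|$. A \emph{flow} is a vector $f\ge0$ whose inflow minus outflow at each vertex $v$ is $d(v)$. A \emph{potential} $y\in\R^V$ is \emph{feasible} if
\[
c(uv)+y(u)-y(v)\ge0\qquad\text{for every arc }uv.
\]
An arc is \emph{tight} for $y$ if equality holds.

The instance is \emph{solvable} if it has a flow and a feasible potential. In that case $\min_f c^\top f=\max_y d^\top y$ by linear programming duality, where $y$ ranges over feasible potentials. A flow $f$ and a feasible potential $y$ are both optimal if and only if every arc with $f(e)>0$ is tight for $y$.

An instance is \emph{normalized} if it has no negative cycle, and $G$ arises from a simple plane triangulation on $n\ge n_0$ vertices by replacing each edge with two opposite arcs. Here $n_0\ge7$ is a sufficiently large constant. Such a graph is strongly connected and has fewer than $6n$ arcs. A normalized instance is thus solvable for every choice of demands.

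\begin{lemma}[Standard conversions]\label{lem:convert}
Each of the following takes $\Ot(n)$ time on inputs of size $O(n)$.
\begin{enumerate}
\item[(a)] Converting a planar min-cost flow problem to an equivalent instance of size $O(n)$. Each new length is a cost or zero. Each new demand is a signed sum of demands and finite capacities.
\item[(b)] Converting a solvable instance to a normalized instance of size $O(n)$, each of whose optimal potentials restricts to an optimal potential of the original. Polynomially bounded integer lengths remain so.
\item[(c)] Deciding whether an instance has a flow and whether it has a feasible potential, and computing an optimal flow from an optimal potential.
\end{enumerate}
\end{lemma}

\subsection{Variable fixing}\label{sec:overview-fixing}

The outer method works on a normalized instance. It keeps a partition of $V$ into \emph{clusters}, which start as singletons. To \emph{fix} an arc $uv$ whose ends lie in different clusters means to set $c(vu)\gets-c(uv)$ and merge the two clusters. From then on $uv$ is tight for every feasible potential. The graph itself never changes.

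Write $d(X)=\sum_{v\in X}d(v)$, and choose a representative $v_X$ in each cluster $X$. A \emph{phase} begins by computing
\[
\Delta=\max_X|d(X)|,\qquad \theta=\frac{\Delta}{7n^3}.
\]
If $\Delta=0$, the method stops. Otherwise, a cluster is \emph{active} if $|d(X)|\ge\theta$. Let $X_0$ be a cluster attaining $\Delta$. The \emph{rounded demand} $\hat d$ is defined as follows:
\begin{itemize}
\item for $X\ne X_0$, $\hat d(v_X)$ is $d(X)/\theta$ rounded toward zero;
\item $\hat d$ is zero on vertices that are not representatives;
\item $\hat d(v_{X_0})$ is chosen so that $\hat d$ sums to zero.
\end{itemize}
So $\hat d$ is integral, is supported on representatives of active clusters, and satisfies $\|\hat d\|_\infty\le7n^3+n\le8n^3$.

\begin{definition}[Shipments]
A \emph{shipment} $(s,t,x)$ consists of two distinct vertices and an amount $x>0$. A list of shipments is \emph{optimal for $\hat d$} if sending each amount $x$ along a shortest $s$-$t$ path gives an optimal flow of $(G,c,\hat d)$. This does not depend on which shortest paths are chosen. A shipment is \emph{heavy} if $x\ge n$.
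\end{definition}

A phase is \emph{valid} if it finds a list of at most $6n$ shipments that is optimal for $\hat d$, and then fixes arcs so that:
\begin{enumerate}
\item[(V1)] each fixed arc lies on a shortest $s$-$t$ path for some heavy shipment $(s,t,x)$, with respect to the lengths at the start of the phase;
\item[(V2)] at the end, the two ends of each heavy shipment lie in one cluster.
\end{enumerate}

\begin{theorem}[Variable fixing]\label{thm:fixing}
Run valid phases on a normalized instance with $n$ vertices, and let $K_i$ be the number of active clusters in phase $i$. Then the instance stays normalized and $\sum_iK_i\le10n$. In particular the method stops. When it does, every feasible potential for the final lengths is an optimal potential of the original instance.
\end{theorem}

\subsection{Sparse phases}

The next data structure executes a phase with few active clusters.

\begin{theorem}[Sparse routing]\label{thm:ds}
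Consider a normalized instance with $n$ vertices, a partition into clusters, and a parameter $1\le r\le n^{2/3}$. There is a deterministic data structure with the following procedures.
\begin{itemize}
\item \textsc{Initialize}$()$: Preprocess the current lengths in $\Ot(n)$ time.
\item \textsc{Route}$(\hat d)$: The input is an integer demand vector with entries bounded by $n^{O(1)}$, supported on a given set of $K\le n/r$ vertices. Return fewer than $K$ shipments that are optimal for $\hat d$, in $\Ot(Kn/\sqrt r)$ time.
\item \textsc{Join}$(L)$: This is called once after \textsc{Route}, with a subset $L$ of the returned shipments. Fix arcs that lie on shortest paths of shipments in $L$, with respect to the lengths before the call, until the ends of each shipment in $L$ share a cluster. If $j$ arcs are fixed, the time is $\Ot((K+j)n/\sqrt r)$.
\end{itemize}
\end{theorem}

\subsection{From integer demands to real demands}

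Algorithm~\ref{alg:main} combines these two components with a solver for the remaining phases.

\begin{algorithm}[H]
\caption{Optimal potential for real demands}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{Solve}{$G,c,d,r$}
\State Make each vertex a cluster and call \textsc{Initialize}$()$
\While{some cluster $X$ has $d(X)\ne0$}
  \State Compute the active clusters, their number $K$, and the rounded demand $\hat d$
  \If{$K\le n/r$} \Comment{sparse phase}
    \State $L\gets$ the heavy shipments returned by \textsc{Route}$(\hat d)$
    \State \textsc{Join}$(L)$
  \Else \Comment{dense phase}
    \State $\hat f\gets$ \textsc{Oracle}$(G,c,\hat d)$
    \For{each arc $e$ with $\hat f(e)\ge n$}
      \State Fix $e$ if its ends are in different clusters
    \EndFor
    \State \textsc{Initialize}$()$
  \EndIf
\EndWhile
\State \Return a feasible potential for the current lengths
\EndProcedure
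\end{algorithmic}
\end{algorithm}

\begin{theorem}[Reduction]\label{thm:reduction}
Let $(G,c,d)$ be a normalized instance with $n$ vertices, and let $n\le T\le n^2$. Suppose that \textsc{Oracle} finds, in expected time $T$, an optimal flow of any normalized instance $(G,c',d')$ such that every entry of $c'$ equals an entry of $c$ up to sign, and $d'$ is integral with $\|d'\|_\infty\le8n^3$. Then Algorithm~\ref{alg:main} with $r=(n^2/T)^{2/3}$ returns an optimal potential of $(G,c,d)$ in $\Ot(n^{4/3}T^{1/3})$ expected time.
\end{theorem}

\begin{proof}
Sparse phases are valid by Theorem~\ref{thm:ds}. In a dense phase, regard each arc $uv$ with $\hat f(uv)>0$ as a shipment $(u,v,\hat f(uv))$. Such an arc is tight for some feasible potential, so it is a shortest $u$-$v$ path. These at most $6n$ shipments are therefore optimal for $\hat d$, and the loop ensures (V1) and (V2). Fixing only replaces a length by the negative of another length, so each call to \textsc{Oracle} is allowed. Correctness now follows from Theorem~\ref{thm:fixing}.

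Keep the clusters in a union-find structure and in a heap keyed by $|d(X)|$. The active clusters are then found in $\Ot(K)$ time. Each rounded value is found by binary search, comparing $7n^3|d(X)|$ with integer multiples of $\Delta$. The multiples are formed by repeated doubling and addition.

Fewer than $n$ arcs are ever fixed, and $\sum_iK_i\le10n$. So the sparse phases take $\Ot(n^2/\sqrt r)$ time in total. There are at most $10r$ dense phases, each of expected cost $T+\Ot(n)$. The last line takes $\Ot(n)$ time by Theorem~\ref{thm:sssp} below. The total is
\[
\Ot\big(n^2/\sqrt r+rT\big)=\Ot\big(n^{4/3}T^{1/3}\big).\qedhere
\]
\end{proof}

\subsection{Exchanging lengths and demands}

\begin{lemma}[Planar duality]\label{lem:dual}
Let $(G,c,d)$ be an instance whose underlying graph is connected. In linear time one can construct an instance $(G^*,c^*,d^*)$ on the dual graph with the following properties.
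\begin{enumerate}
\item We have $\|c^*\|_\infty\le\|d\|_1$, and $c^*$ is integral if $d$ is.
\item A map computable in linear time sends the feasible potentials of $(G^*,c^*,d^*)$ onto the flows of $(G,c,d)$. A feasible potential is optimal if and only if its image is.
\end{enumerate}
\end{lemma}

\subsection{Main proof}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Convert the problem to an instance and test whether it is solvable, by Lemma~\ref{lem:convert}(a) and (c). If it has no flow, the problem is infeasible. If it has a flow but no feasible potential, the problem is unbounded. Assume from now on that it is solvable.

In the first case the lengths are polynomially bounded integers. Normalize the instance by Lemma~\ref{lem:convert}(b). Each call $(G,c',d')$ to \textsc{Oracle} then has polynomially bounded integer data. Since there is no negative cycle, some optimal flow is acyclic, and it sends at most $\|d'\|_1$ through each arc. We may thus give every arc capacity $\|d'\|_1$ and use the algorithm of~\cite{DGG22} (Theorem~\ref{thm:ipm} below). This gives $T=\Ot(n)$. Theorem~\ref{thm:reduction} produces an optimal potential in $\Ot(n^{5/3})$ expected time, and Lemma~\ref{lem:convert}(c) turns it into an optimal flow.

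In the second case the demands of the instance are polynomially bounded integers. Treat each connected component separately and apply Lemma~\ref{lem:dual}. The dual instance has an optimal potential, so it is solvable. Its lengths are polynomially bounded integers. The previous paragraph finds an optimal potential for it in $\Ot(n^{5/3})$ expected time, and the image of that potential is an optimal flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Convert, test and normalize as above. Every call to \textsc{Oracle} has polynomially bounded integer demands and no finite capacities. The second case of Theorem~\ref{thm:onesided} therefore implements it with $T=\Ot(n^{5/3})$. Theorem~\ref{thm:reduction} returns an optimal potential in expected time
\[
\Ot\big(n^{4/3}\cdot n^{5/9}\big)=\Ot\big(n^{17/9}\big),
\]
and Lemma~\ref{lem:convert}(c) gives an optimal flow.

The innermost solver is the only randomized step. Replacing it by the deterministic algorithm in Theorem~\ref{thm:ipm} changes the three running times to $n^{1+o(1)}$, $n^{5/3+o(1)}$ and $n^{17/9+o(1)}$.

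It remains to bound the size of the numbers on rational inputs. Consider one run of Algorithm~\ref{alg:main}. Each length is an initial length up to sign, and each $d(X)$ is a sum of initial demands. Each stored distance or potential is a signed sum of $n^{O(1)}$ lengths, as noted at the end of Section~\ref{sec:ds}. Lemmas~\ref{lem:convert} and~\ref{lem:dual} also form signed sums of $n^{O(1)}$ terms, and Algorithm~\ref{alg:main} is nested only twice. So all numbers passed between subroutines have polynomial size. The shortest path subroutines are strongly polynomial, and the innermost solver receives only $O(\log n)$-bit integers. Hence the whole algorithm is strongly polynomial.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
For a graph $H$ without negative cycles, $\dist_H(u,v)$ is the length of a shortest $u$-$v$ path. A feasible potential $y$ satisfies $y(v)-y(u)\le\dist_H(u,v)$. If equality holds, we call the pair $(u,v)$ tight. Every arc on every shortest $u$-$v$ path is then tight as well. Given a feasible potential, Dijkstra's algorithm can be run on the nonnegative lengths $c(uv)+y(u)-y(v)$.

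We use the following published results.

\paragraph{Flows with integer data.}
\begin{theorem}[{\cite[Theorem 1]{DGG22}}; \cite{BCK23}]\label{thm:ipm}
Consider a directed planar graph with $n$ vertices and $O(n)$ arcs, whose demands, capacities and costs are integers of absolute value $n^{O(1)}$. A minimum-cost flow can be computed in $\Ot(n)$ expected time. It can also be computed deterministically in $n^{1+o(1)}$ time.
\end{theorem}

\paragraph{Planar shortest paths.}
\begin{theorem}[\cite{FR06,KMW10}]\label{thm:sssp}
Given a planar digraph of size $n$ with real lengths, one can find a feasible potential or detect a negative cycle in $\Ot(n)$ time.
\end{theorem}

Applied to the residual graph, Theorem~\ref{thm:sssp} checks whether a flow is optimal. We may therefore assume that the randomized solver in Theorem~\ref{thm:ipm} never errs.

\begin{theorem}[$r$-division with few holes \cite{KMS13}]\label{thm:rdiv}
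Given a plane triangulation with $n$ vertices and $1\le r\le n$, one can find in linear time $O(n/r)$ connected subgraphs, called pieces, such that each edge lies in one or two pieces and the following holds. Each piece $P$ has size $O(r)$. The set $\partial P$ of vertices that $P$ shares with other pieces has size $O(\sqrt r)$ and lies on $O(1)$ faces of $P$.
\end{theorem}

In a normalized instance, a piece contains both arcs of each of its edges, so it is strongly connected. Write $\partial=\bigcup_P\partial P$. The \emph{dense distance graph} of $P$ is the complete digraph on $\partial P$ in which the arc $uv$ has length $\dist_P(u,v)$.

\begin{theorem}[\cite{FR06,Kle05,KMNS17}; see also \cite{GK18}]\label{thm:fr}
Suppose that the lengths are real and there is no negative cycle. The dense distance graph of one piece can be computed and preprocessed in $\Ot(r)$ time. Once this is done for all pieces, let $H$ be the union of the dense distance graphs and any set $A$ of further arcs, possibly on further vertices. Given $A$, a source, and any feasible potential of $H$, the distances from the source and a shortest path tree of $H$ can be computed in $\Ot(n/\sqrt r+|A|)$ time.
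\end{theorem}

The algorithms in Theorems~\ref{thm:sssp} to~\ref{thm:fr} are deterministic and strongly polynomial. They only add, subtract and compare lengths.

\section{Variable fixing}\label{sec:fixing}

This section proves Theorem~\ref{thm:fixing}. The arguments are those of~\cite{Tar85,Fuj86,GT88,Orl93}, restated for shipments.

\subsection{Proximity}

\begin{lemma}\label{lem:proximity}
Let $(G,c,d_1)$ and $(G,c,d_2)$ be normalized instances, and let $f_1$ be an optimal flow of the first. Then the second has an optimal flow $f_2$ with $\|f_2-f_1\|_\infty\le\frac12\|d_2-d_1\|_1$.
\end{lemma}

\begin{proof}
Let $f$ be any optimal flow for $d_2$. Decompose $f-f_1$ into weighted simple paths and cycles that traverse an arc forward only if $f>f_1$ on it, and backward only if $f<f_1$ on it. The paths lead from vertices with $d_2<d_1$ to vertices with $d_2>d_1$. Their total weight is $\frac12\|d_2-d_1\|_1$.

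Let $\sigma$ be the sum of the cycles. Both $f_1+\sigma$ and $f-\sigma$ lie between $f_1$ and $f$ in each coordinate. So they are flows for $d_1$ and $d_2$, respectively. Optimality of $f_1$ gives $c^\top\sigma\ge0$. Hence $f_2=f-\sigma$ is optimal for $d_2$, and it differs from $f_1$ only by the paths.
\end{proof}

At the start of a phase, let $\bar d$ be the vector with $\bar d(v_X)=d(X)$ for each cluster $X$ and zeros elsewhere. Rounding changes each entry other than $\bar d(v_{X_0})$ by less than $\theta$. The change at $v_{X_0}$ is at most the sum of the other changes. Therefore
\begin{equation}\label{eq:rounding}
\|\bar d-\theta\hat d\|_1<2n\theta.
\end{equation}

\begin{lemma}\label{lem:aggregate}
The quantity $d^\top y-\bar d^\top y$ is the same for all feasible potentials $y$ of the current lengths.
\end{lemma}

\begin{proof}
The fixed arcs connect each cluster $X$, and they are tight for every feasible $y$. So $y(v)-y(v_X)$ does not depend on $y$ for $v\in X$. Now use
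\[
d^\top y-\bar d^\top y=\sum_X\sum_{v\in X}d(v)\big(y(v)-y(v_X)\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:safe}
A valid phase creates no negative cycle, and it does not change the set of optimal potentials of $(G,c,d)$.
\end{lemma}

\begin{proof}
Let $c$ denote the lengths at the start of the phase, and let $Y$ be the set of optimal potentials at that time. By Lemma~\ref{lem:aggregate}, $Y$ is also the set of optimal potentials of $(G,c,\bar d)$.

Let $e$ be an arc fixed in the phase. By (V1), the shortest paths of the shipments can be chosen so that a heavy one uses $e$. This gives an optimal flow $\hat f$ for $\hat d$ with $\hat f(e)\ge n$. Then $\theta\hat f$ is optimal for $\theta\hat d$. By Lemma~\ref{lem:proximity} and~\eqref{eq:rounding}, some optimal flow $f$ for $\bar d$ has $f(e)>\theta n-n\theta=0$. So $e$ is tight for every $y\in Y$.

Since there was no negative cycle, $c(vu)\ge-c(uv)$ for each arc $uv$. Fixing can therefore only lower lengths. The new feasible potentials are exactly the old ones for which all newly fixed arcs are tight. This set contains $Y$, which is nonempty. Hence there is no negative cycle, and the maximizers of $d^\top y$ are still $Y$.
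\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixing}}

Let $\Delta_i$ be the value of $\Delta$ in phase $i$.

\begin{lemma}\label{lem:drop}
If phase $i$ is valid, then $\Delta_{i+1}\le\Delta_i/n$.
\end{lemma}

\begin{proof}
Let $Z$ be a cluster at the end of the phase. It is a union of old clusters, so $d(Z)=\bar d(Z)$. The number $\hat d(Z)$ is the net amount shipped into $Z$. By (V2), every shipment with exactly one end in $Z$ has amount less than $n$. There are at most $6n$ shipments, so $|\hat d(Z)|\le6n^2$. Together with~\eqref{eq:rounding}, this gives
\[
|d(Z)|\le(6n^2+2n)\theta\le7n^2\theta=\Delta_i/n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixing}]
The instance stays normalized by Lemma~\ref{lem:safe}. Clusters only merge, so fewer than $2n$ distinct sets are ever clusters. Suppose that a set $X$ is an active cluster for the first time in phase $i$. Since $n\ge7$, Lemma~\ref{lem:drop} gives
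\[
|d(X)|\ge\frac{\Delta_i}{7n^3}\ge\frac{\Delta_i}{n^4}>\Delta_k\qquad\text{for every phase }k\ge i+5.
\]
By the definition of $\Delta_k$, the set $X$ is not a cluster in any such phase. So each set is an active cluster in at most five phases, and $\sum_iK_i\le10n$. Every phase has an active cluster, so the method stops.

At that point $\bar d=0$. By Lemma~\ref{lem:aggregate}, $d^\top y$ is constant on the feasible potentials of the final lengths, so all of them are optimal for those lengths. By Lemma~\ref{lem:safe}, they are optimal for the original instance.
\end{proof}

\section{Routing sparse demands}\label{sec:ds}

This section proves Theorem~\ref{thm:ds}. Fix an $r$-division from Theorem~\ref{thm:rdiv}. Since $r\le n^{2/3}$ and $n\ge n_0$, no piece contains every vertex, so each $\partial P$ is nonempty. We will also use $r\le n/\sqrt r$.

Between phases, the data structure stores the following for the current lengths:
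\begin{enumerate}
\item[(I1)] for each piece $P$, its preprocessed dense distance graph and a feasible potential of $P$;
\item[(I2)] a function $p:\partial\to\R$ that is the restriction of a feasible potential of $G$.
\end{enumerate}
By (I1), a Dijkstra search inside one piece takes $\Ot(r)$ time.

\subsection{The compressed graph}

Let $S$ be the set of $K\le n/r$ vertices given to \textsc{Route}. We call them \emph{terminals}. For a piece $P$, let $S_P$ be the set of terminals in $V(P)\setminus\partial P$. The sets $S_P$ are disjoint. Call $P$ \emph{crowded} if $|S_P|\ge\sqrt r$.

\begin{definition}[Compressed graph]
The graph $H$ is the union of all dense distance graphs and the following \emph{explicit} arcs:
\begin{itemize}
\item for each crowded piece $P$, all arcs of $P$;
\item for each other piece $P$, each $u\in S_P$, and each $v\in(S_P\cup\partial P)\setminus\{u\}$, the arcs $uv$ and $vu$, with lengths $\dist_P(u,v)$ and $\dist_P(v,u)$.
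\end{itemize}
Each arc of $H$ is labelled with the piece it comes from.
\end{definition}

\begin{lemma}\label{lem:distances}
For all $u,v\in V(H)$ we have $\dist_H(u,v)=\dist_G(u,v)$. Moreover, every feasible potential of $H$ extends to a feasible potential of $G$.
\end{lemma}

\begin{proof}
Each arc of $H$ has the length of a path in $G$ with the same ends. So $\dist_H\ge\dist_G$.

For the converse, cut a simple shortest $u$-$v$ path of $G$ at every vertex of $H$, and let $Q$ be one of the resulting subpaths. The inner vertices of $Q$ lie outside $\partial$, so $Q$ lies in a single piece $P$. If $P$ is crowded, then $Q$ is a single arc, and that arc belongs to $H$. Otherwise both ends of $Q$ lie in $S_P\cup\partial P$, and $H$ joins them by an arc no longer than $Q$.

Finally, let $q$ be feasible for $H$, and define $\tilde q(v)=\min_{u\in V(H)}\big(q(u)+\dist_G(u,v)\big)$ for $v\in V$. The triangle inequality makes $\tilde q$ feasible for $G$. For $u,v\in V(H)$ we have $q(v)\le q(u)+\dist_H(u,v)=q(u)+\dist_G(u,v)$. Hence $\tilde q=q$ on $V(H)$.
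\end{proof}

\begin{lemma}\label{lem:build}
The graph $H$ has $O(n/\sqrt r)$ vertices and explicit arcs. The explicit arcs and a feasible potential of $H$ can be computed in $\Ot(Kr+n/\sqrt r)$ time.
\end{lemma}

\begin{proof}
A crowded piece contributes $O(r)=O(|S_P|\sqrt r)$ explicit arcs. Any other piece contributes at most $2|S_P|(|S_P|+|\partial P|)=O(|S_P|\sqrt r)$. The sum is $O(K\sqrt r)=O(n/\sqrt r)$, and $|\partial|=O(n/\sqrt r)$ as well. The lengths are obtained from one forward and one backward search inside $P$ for each terminal in $S_P$.

For each piece $P$ and each $v\in V(P)$, define
\[
p'(v)=\min_{u\in\partial P}\big(p(u)+\dist_P(u,v)\big).
\]
By (I2), $p'=p$ on $\partial P$, so $p'$ is well defined on $V$. It is feasible on each piece, hence on $G$, and hence on $H$. To know $p'$ on $V(H)$, we evaluate it only in the at most $K$ pieces with $S_P\ne\emptyset$. Each of them needs one Dijkstra search from all of $\partial P$ at once.
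\end{proof}

\subsection{Scaling with shipments}

The procedure \textsc{Route} runs the scaling method of Edmonds and Karp~\cite{EK72}, but stores the flow as a list $\mathcal L$ of shipments between terminals. The \emph{excess} of a terminal $v$ is the net amount shipped into $v$, minus $\hat d(v)$. The \emph{residual graph} $H_{\mathcal L}$ consists of $H$ and, for each shipment $(s,t,x)\in\mathcal L$, a \emph{backward arc} $ts$ of length $-\dist_G(s,t)$. That distance is stored with the shipment.

The procedure starts with $\mathcal L$ empty and with the potential $q$ from Lemma~\ref{lem:build}. The parameter $\delta$ starts at the smallest power of two with $\delta\ge\max\{1,\|\hat d\|_\infty\}$. It is halved after each \emph{stage}, and the last stage has $\delta=1$. In a stage, the following steps are repeated while some terminal $a$ has excess at least $\delta$ and some terminal $b$ has excess at most $-\delta$.

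\begin{enumerate}
\item Using $q$ and Theorem~\ref{thm:fr}, compute a shortest path tree from $a$ in $H_{\mathcal L}$. Replace $q$ by the distances from $a$. Let $Q$ be the tree path to $b$.
\item For each backward arc of $Q$, decrease the corresponding shipment by $\delta$. For each maximal subpath of $Q$ made of arcs of $H$, say from $s$ to $t$, add the shipment $(s,t,\delta)$. Discard shipments of amount zero.
\item While the shipments, viewed as undirected edges, contain a cycle, push around that cycle in a direction that decreases some shipment. Stop when a shipment reaches zero, and discard it.
\end{enumerate}

In step~2, each of $s$ and $t$ is $a$, $b$, or an end of a backward arc. So both are terminals.

\begin{lemma}\label{lem:route}
\textsc{Route} ends in $\Ot(Kn/\sqrt r)$ time with fewer than $K$ shipments, and they are optimal for $\hat d$. The final $q$ is feasible for $H$, and $q(t)-q(s)=\dist_G(s,t)$ for every returned shipment $(s,t,x)$.
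\end{lemma}

\begin{proof}
We show that the following hold before and after each repetition:
\begin{enumerate}
\item[(i)] $q$ is feasible for $H$, and $q(t)-q(s)=\dist_G(s,t)$ for every shipment $(s,t,x)$;
\item[(ii)] the shipments form a forest, and their amounts are positive multiples of $\delta$.
\end{enumerate}
By Lemma~\ref{lem:distances}, (i) holds if and only if $q$ is feasible for $H_{\mathcal L}$. So step~1 is a legal use of Theorem~\ref{thm:fr}. The new distances are finite because $H$ is strongly connected. They are feasible for $H_{\mathcal L}$, so (i) still holds for the old shipments.

Consider a subpath from $s$ to $t$ in step~2. It lies on a shortest path from $a$, so its length is $q(t)-q(s)$. This is at most $\dist_G(s,t)$ by feasibility, and at least $\dist_G(s,t)$ because the subpath lies in $H$. So (i) holds for the new shipment, and its distance is known. The path $Q$ is simple, so each shipment is decreased at most once and stays nonnegative. Step~3 creates no shipment and changes no excess. It pushes multiples of $\delta$ and restores the forest. Halving $\delta$ also preserves (ii).

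Each repetition moves $\delta$ units of excess from $a$ to $b$, so it lowers the total positive excess by $\delta$. The excesses sum to zero. At the end of a stage, either all of them are below $\delta$ or all of them are above $-\delta$. In both cases the total positive excess is less than $K\delta$. It is also at most $K\delta$ at the very start. Hence each stage has at most $2K$ repetitions, and there are $O(\log n)$ stages.

After the last stage the excesses are integers that sum to zero and are all nonpositive or all nonnegative. So they all vanish. Sending the shipments along shortest paths thus gives a flow for $\hat d$. Extend $q$ to a feasible potential of $G$ by Lemma~\ref{lem:distances}. By (i), this flow uses only tight arcs, so it is optimal.

It remains to bound the time of one repetition. Step~1 takes $\Ot(n/\sqrt r)$ time by Theorem~\ref{thm:fr} and Lemma~\ref{lem:build}, since there are fewer than $K$ backward arcs. Step~2 scans $O(n/\sqrt r)$ arcs and adds at most $K$ shipments. For step~3, insert the fewer than $2K$ shipments one at a time into a dynamic forest, and cancel the cycle that each one closes. This takes $O(K\log K)$ time with dynamic trees~\cite{ST83,GGT91}. There are $O(K\log n)$ repetitions, and the setup cost in Lemma~\ref{lem:build} is within the claimed bound because $r\le n/\sqrt r$.
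\end{proof}

\subsection{Proof of Theorem~\ref{thm:ds}}

\begin{proof}
We treat the three procedures in turn.

\emph{\textsc{Initialize}.}
Compute a feasible potential of $G$ by Theorem~\ref{thm:sssp}, and restrict it to each piece and to $\partial$. Compute all dense distance graphs by Theorem~\ref{thm:fr}. This establishes (I1) and (I2) in $\Ot(n)$ time.

\emph{\textsc{Route}.}
This is Lemma~\ref{lem:route}. We keep $H$ and the final $q$ for the next call.

\emph{\textsc{Join}.}
Clusters are merged as soon as an arc is selected for fixing. The changes of length are postponed to the end of the call.

For each shipment $(s,t,x)\in L$, use $q$ and Theorem~\ref{thm:fr} to find a shortest $s$-$t$ path $Q$ in $H$. Scan the arcs $uv$ of $Q$. If $u$ and $v$ share a cluster, do nothing. Otherwise \emph{expand} the arc: compute a shortest $u$-$v$ path inside its piece, walk along that path, and select each arc whose ends are currently in different clusters. Afterwards $u$ and $v$ share a cluster. So $s$ and $t$ share a cluster when the scan ends.

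We check that each selected arc lies on a shortest $s$-$t$ path of $G$. Replace every arc of $Q$ by a shortest path in its piece, using the computed path for each expanded arc. By Lemma~\ref{lem:distances}, the result is an $s$-$t$ walk $W$ of length $\dist_G(s,t)$ that contains the selected arcs. If $G$ has cycles of length zero, $W$ may repeat vertices. We therefore read ``shortest path'' in (V1) and in the specification of \textsc{Join} as allowing repeated vertices. Lemma~\ref{lem:safe} is unaffected, since sending a shipment along any walk of length $\dist_G(s,t)$ gives a flow of the same cost.

At the end, fix the selected arcs. For each piece that contains an arc whose length changed, recompute (I1) by Theorems~\ref{thm:sssp} and~\ref{thm:fr}. Finally, set $p$ to the restriction of $q$ to $\partial$.

To verify (I2), let $\tilde q$ be a feasible extension of $q$ for the old lengths, which exists by Lemma~\ref{lem:distances}. By Lemma~\ref{lem:route}, each pair $(s,t)$ from $L$ is tight for $\tilde q$. So every arc of the corresponding walk $W$ is tight, and in particular every selected arc is. Hence $\tilde q$ remains feasible after those arcs are fixed. This proves (I2), and it also shows that no negative cycle appears.

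The searches and scans take $\Ot(Kn/\sqrt r)$ time. Each expansion selects at least one arc, so there are at most $j$ expansions, each costing $\Ot(r)$. At most $2j$ pieces are rebuilt, again at $\Ot(r)$ each. Since $r\le n/\sqrt r$, the total is $\Ot((K+j)n/\sqrt r)$.
\end{proof}

Each potential computed in step~1 of \textsc{Route} consists of distances in a residual graph. Such a distance is a sum of at most $n$ terms, each of which is, up to sign, the length of a simple path in $G$. The extension in Lemma~\ref{lem:build} adds one more such term, and it is replaced at the first repetition. So stored potentials are always signed sums of $n^{O(1)}$ lengths, and they do not grow from phase to phase.

\section{Planar duality}\label{sec:dual}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Choose a spanning tree of the underlying graph. There is a unique vector $f^0\in\R^E$, supported on the tree and possibly with negative entries, whose inflow minus outflow is $d$. Each of its entries is, up to sign, the total demand of a subtree or zero. So $\|f^0\|_\infty\le\|d\|_1$, and $f^0$ is integral if $d$ is.

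Embed $G$ in the plane, and let $\lf(e)$ and $\rf(e)$ be the faces on the two sides of an arc $e$. The graph $G^*$ has one vertex per face. For each arc $e$ it has an arc $e^*$ from $\lf(e)$ to $\rf(e)$. Define
\[
c^*(e^*)=f^0(e),\qquad
d^*(\phi)=\sum_{e:\,\rf(e)=\phi}c(e)-\sum_{e:\,\lf(e)=\phi}c(e).
\]
The entries of $d^*$ sum to zero, and the first claim holds.

For a potential $\pi$ on the faces, let
\[
f_\pi(e)=f^0(e)+\pi(\lf(e))-\pi(\rf(e)).
\]
The face boundaries of a connected plane graph span its space of circulations. So the vectors $f_\pi$ are exactly the real vectors whose inflow minus outflow is $d$. The inequality $f_\pi(e)\ge0$ is the feasibility constraint of $\pi$ on $e^*$. Hence $\pi\mapsto f_\pi$ maps the feasible potentials onto the flows. Finally,
\[
c^\top f_\pi=c^\top f^0-(d^*)^\top\pi,
\]
so $f_\pi$ has minimum cost exactly when $\pi$ maximizes $(d^*)^\top\pi$.
\end{proof}

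\begin{thebibliography}{BKMNW17}
\small

\bibitem[AKLR18]{AKLR18}
M.~K. Asathulla, S.~Khanna, N.~Lahn, and S.~Raghvendra.
A faster algorithm for minimum-cost bipartite perfect matching in planar graphs. In \emph{SODA}, 2018.

\bibitem[BCK+23]{BCK23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow. In \emph{FOCS}, 2023.

\bibitem[BK09]{BK09}
G.~Borradaile and P.~N. Klein.
An $O(n\log n)$ algorithm for maximum $st$-flow in a directed planar graph. \emph{J. ACM}, 56(2), 2009.

\bibitem[BKM+17]{BKMNW17}
G.~Borradaile, P.~N. Klein, S.~Mozes, Y.~Nussbaum, and C.~Wulff-Nilsen.
Multiple-source multiple-sink maximum flow in directed planar graphs in near-linear time. \emph{SIAM J. Comput.}, 46(4), 2017.

\bibitem[CKL+22]{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
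Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

\bibitem[DGG+22]{DGG22}
S.~Dong, Y.~Gao, G.~Goranci, Y.~T. Lee, R.~Peng, S.~Sachdeva, and G.~Ye.
Nested dissection meets IPMs: Planar min-cost flow in nearly-linear time. In \emph{SODA}, 2022. arXiv:2205.01562.

\bibitem[DOSV26]{DOSV26}
D.~Dadush, J.~B. Orlin, A.~Sidford, and L.~A. V\'egh.
From incremental transitive cover to strongly polynomial maximum flow. In \emph{SODA}, 2026.

\bibitem[DS08]{DS08}
S.~I. Daitch and D.~A. Spielman.
Faster approximate lossy generalized flow via interior point algorithms. In \emph{STOC}, 2008.

\bibitem[EK72]{EK72}
J.~Edmonds and R.~M. Karp.
Theoretical improvements in algorithmic efficiency for network flow problems. \emph{J. ACM}, 19(2), 1972.

\bibitem[FR06]{FR06}
J.~Fakcharoenphol and S.~Rao.
Planar graphs, negative weight edges, shortest paths, and near linear time. \emph{J. Comput. Syst. Sci.}, 72(5), 2006.

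\bibitem[FT87]{FT87}
A.~Frank and \'E.~Tardos.
An application of simultaneous diophantine approximation in combinatorial optimization. \emph{Combinatorica}, 7(1), 1987.

\bibitem[Fuj86]{Fuj86}
S.~Fujishige.
A capacity-rounding algorithm for the minimum-cost circulation problem: A dual framework of the Tardos algorithm. \emph{Math. Program.}, 35, 1986.

\bibitem[GGT91]{GGT91}
A.~V. Goldberg, M.~D. Grigoriadis, and R.~E. Tarjan.
Use of dynamic trees in a network simplex algorithm for the maximum flow problem. \emph{Math. Program.}, 50, 1991.

\bibitem[GK18]{GK18}
P.~Gawrychowski and A.~Karczmarz.
Improved bounds for shortest paths in dense distance graphs. In \emph{ICALP}, 2018.

\bibitem[GT88]{GT88}
Z.~Galil and \'E.~Tardos.
An $O(n^2(m+n\log n)\log n)$ min-cost flow algorithm. \emph{J. ACM}, 35(2), 1988.

\bibitem[Has81]{Has81}
R.~Hassin.
Maximum flow in $(s,t)$ planar networks. \emph{Inf. Process. Lett.}, 13(3), 1981.

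\bibitem[HKRS97]{HKRS97}
M.~R. Henzinger, P.~Klein, S.~Rao, and S.~Subramanian.
Faster shortest-path algorithms for planar graphs. \emph{J. Comput. Syst. Sci.}, 55(1), 1997.

\bibitem[II90]{II90}
H.~Imai and K.~Iwano.
Efficient sequential and parallel algorithms for planar minimum cost flow. In \emph{SIGAL}, 1990.

\bibitem[Kle05]{Kle05}
P.~N. Klein.
Multiple-source shortest paths in planar graphs. In \emph{SODA}, 2005.

\bibitem[KMNS17]{KMNS17}
H.~Kaplan, S.~Mozes, Y.~Nussbaum, and M.~Sharir.
Submatrix maximum queries in Monge matrices and partial Monge matrices, and their applications. \emph{ACM Trans. Algorithms}, 13(2), 2017.

\bibitem[KMS13]{KMS13}
P.~N. Klein, S.~Mozes, and C.~Sommer.
Structured recursive separator decompositions for planar graphs in linear time. In \emph{STOC}, 2013.

\bibitem[KMW10]{KMW10}
P.~N. Klein, S.~Mozes, and O.~Weimann.
Shortest paths in directed planar graphs with negative lengths: A linear-space $O(n\log^2 n)$-time algorithm. \emph{ACM Trans. Algorithms}, 6(2), 2010.

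\bibitem[KN13]{KN13}
H.~Kaplan and Y.~Nussbaum.
Min-cost flow duality in planar networks. arXiv:1306.6728, 2013.

\bibitem[KS19]{KS19}
A.~Karczmarz and P.~Sankowski.
Min-cost flow in unit-capacity planar graphs. In \emph{ESA}, 2019.

\bibitem[LR19]{LR19}
N.~Lahn and S.~Raghvendra.
A faster algorithm for minimum-cost bipartite matching in minor-free graphs. In \emph{SODA}, 2019.

\bibitem[MN95]{MN95}
G.~L. Miller and J.~Naor.
Flow in planar graphs with multiple sources and sinks. \emph{SIAM J. Comput.}, 24(5), 1995.

\bibitem[Orl93]{Orl93}
J.~B. Orlin.
A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.}, 41(2), 1993. Announced at STOC 1988.

\bibitem[Orl13]{Orl13}
J.~B. Orlin.
Max flows in $O(nm)$ time, or better. In \emph{STOC}, 2013.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.

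\bibitem[Tar85]{Tar85}
\'E.~Tardos.
A strongly polynomial minimum cost circulation algorithm. \emph{Combinatorica}, 5(3), 1985.

\end{thebibliography}

\appendix
\section{Appendix}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
(a) If the demands do not sum to zero, the problem is infeasible. Otherwise, keep the arcs of infinite capacity. For an arc $uv$ with finite capacity $\kappa$ and cost $\gamma$, place a new vertex $w$ of demand $\kappa$ on the arc. Replace $uv$ by an arc $uw$ of length $\gamma$ and an arc $vw$ of length $0$, and lower the demand of $v$ by $\kappa$. Sending $x\in[0,\kappa]$ on $uv$ corresponds to sending $x$ on $uw$ and $\kappa-x$ on $vw$, at the same cost. The underlying graph is only subdivided, so it stays planar.

(b) Let $\Lambda=\sum_e|c(e)|$. Loops have nonnegative length and can be deleted. Among parallel arcs, keep a shortest one. These steps do not change the feasible potentials. Add isolated vertices of demand zero until there are at least $n_0$ vertices. Extend the underlying simple graph to a triangulation, and give each missing arc the length $\Lambda$.

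It suffices to find an optimal potential of the old instance that satisfies the new constraints. Then there is no negative cycle and the optimal value is unchanged, so every new optimal potential is an old one. Take an optimal flow $f$ of the old instance. Its residual graph has all old arcs, together with the reverse of each arc $e$ with $f(e)>0$, at length $-c(e)$. This graph has no negative cycle. Let $y(v)$ be the least length of a residual path that ends at $v$, where the empty path is allowed. Then $y$ is feasible and is tight on the support of $f$, so it is optimal. A simple residual path uses each old arc at most once, so $-\Lambda\le y\le0$. Hence $y$ satisfies the constraint of every arc of length $\Lambda$. This potential is used only in the proof and is not computed.

(c) Theorem~\ref{thm:sssp} decides whether a feasible potential exists. By Lemma~\ref{lem:dual}, a flow exists if and only if, in each connected component, the demands sum to zero and the dual instance has a feasible potential. Theorem~\ref{thm:sssp} finds such a potential if there is one, and Lemma~\ref{lem:dual} turns it into a flow. This is the method of~\cite{MN95}.

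Given an optimal potential $y$, apply the same procedure to the subgraph of arcs that are tight for $y$. Every optimal flow is supported on that subgraph, so the procedure finds a flow. That flow uses only tight arcs and is therefore optimal.
\end{proof}

\end{document}
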